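\documentclass{amsart}
\usepackage{amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{fact}[equation]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbH}{\mathbb H}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\tM}{\widetilde M}
\newcommand{\cD}{\mathcal D}
\newcommand{\QG}{\mathrm{QG}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Int}{int}

\title{The components of the space of quasigeodesic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
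We show that each connected component of the space of quasigeodesic flows on a closed hyperbolic $3$-manifold is path connected and contains exactly one pseudo-Anosov flow up to isotopy. This establishes the homotopy form of Calegari's conjecture, which we prove for vector fields as well as for continuous flows.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $M$ be a closed oriented hyperbolic $3$-manifold. The \emph{quasigeodesic} flows on $M$ are those whose orbits lift to quasigeodesics in $\bbH^3$. They form an open subset $\QG(M)$ of the space of continuous $\bbR$-actions with the compact-open topology. The \emph{pseudo-Anosov} flows are those that contract one singular foliation and expand a transverse one. These are scarce: Gabai and Li have recently shown that there are only finitely many up to orbit equivalence \cite{GL}.

Calegari proposed that pseudo-Anosov flows should be the normal forms of quasigeodesic flows \cite{CalBlog}. Building on \cite{Cal,Fra13,Fra15,Fra18}, Frankel and Landry \cite{FL} attach to each $\Phi\in\QG(M)$ a quasigeodesic pseudo-Anosov flow $\Psi(\Phi)$, which we call its \emph{straightening}. Their main theorem says that $\Phi$, restricted to a closed invariant set, is orbit semiconjugate to $\Psi(\Phi)$ by a map homotopic to the inclusion.

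The straightening is built from data at infinity, and no path from $\Phi$ to $\Psi(\Phi)$ comes with it. The introduction of \cite{FL} leaves open the existence of such a path, the question of uniqueness, and the homotopy form of Calegari's conjecture, which asks for a path of quasigeodesic vector fields ending at a pseudo-Anosov one.

Call two flows \emph{isotopic} if a homeomorphism isotopic to the identity takes the oriented orbits of one to those of the other.

\begin{theorem}[Main Theorem]\label{main}
Let $M$ be a closed oriented hyperbolic $3$-manifold.
\begin{enumerate}
\item Every $\Phi\in\QG(M)$ is joined to $\Psi(\Phi)$ by a path of quasigeodesic flows.
\item Each connected component of $\QG(M)$ contains exactly one isotopy class of pseudo-Anosov flows.
\item Suppose that $\Phi\in\QG(M)$ is generated by a Lipschitz (for instance $C^1$) vector field $X_0$. Then there is a homotopy of nonvanishing Lipschitz vector fields $X_s$, smooth for $0<s<1$ and all quasigeodesic, such that $X_1$ generates a pseudo-Anosov flow isotopic to $\Psi(\Phi)$.
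\end{enumerate}
\end{theorem}

Thus straightening is a complete invariant of deformation, and it gives a bijection
\[
\pi_0\,\QG(M)\longrightarrow\{\text{quasigeodesic pseudo-Anosov flows on }M\}/\text{isotopy}.
\]
Since the mapping class group of $M$ is finite, the theorem of Gabai and Li now yields:

\begin{corollary}
The space $\QG(M)$ has finitely many path components.
\end{corollary}

A stronger uniqueness conjecture is also recorded in \cite{FL}: a homotopy class of nonvanishing vector fields should contain at most one quasigeodesic pseudo-Anosov flow up to orbit equivalence. This is false, so in \ref{main}(2) it is necessary to stay among quasigeodesic flows.

\begin{theorem}\label{example}
Some closed hyperbolic $3$-manifold carries two quasigeodesic pseudo-Anosov flows that are homotopic as nonvanishing vector fields but are not orbit equivalent, even after reversing one of them.
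\end{theorem}

\begin{remark}
For flows transverse to a fibration, Theorem~\ref{main}(1) amounts to isotoping a surface homeomorphism to its pseudo-Anosov representative. Our basic move adapts the pruning isotopies of de Carvalho \cite{dC}, which de Carvalho and Hall used to carry out that process \cite{dCH}. Mapping to a product of two trees follows Fathi's approach \cite{Fathi} to Handel's shadowing theorem \cite{Handel}.
\end{remark}

\begin{remark}
Calegari and Loukidou prove a related bijection, between pseudo-Anosov flows without perfect fits and components of the space of uniform quasimorphisms \cite{CL}. Perfect fits are allowed here. We do not determine the higher homotopy groups of $\QG(M)$.
\end{remark}

\subsection{Outline}
Collapsing the positive or the negative sprigs of the compactified flowspace $\bP$ of $\Phi$ produces two dendrites $A$ and $B$, and a map $\delta\colon\bP\to A\times B$. The compactified flowspace of $\Psi(\Phi)$ is an embedded disc $\bQ\subset A\times B$. One should picture $\delta$ as a folded copy of $\bQ$.

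In Part~1 we show that $A$, $B$ and $\bQ$ do not change when $\Phi$ is deformed (\S\ref{s:stable}). We measure the folding by counting components of preimages of balls, and trace it to bigons (\S\ref{s:bigons}).

In Part~2 we unfold. We take a sequence of deformations of $\Phi$ whose counts are minimal in the limit. If a bigon survives in this limit, we find a small one whose sides do not return to it (\S\ref{s:find}). Changing the flow over this bigon lowers a count and raises none, which is a contradiction (\S\ref{s:prune}). The sequence therefore converges to $\Psi(\Phi)$ up to conjugacy, and a local argument completes the path (\S\ref{s:join}). Theorem~\ref{example} is proved independently in \S\ref{s:example}.

\section{Background}

Write $M=\Gamma\backslash\bbH^3$ and $\tM=\bbH^3$, and let $c>0$ be the length of a shortest closed geodesic. Pseudo-Anosov flows are topological, as in \cite[\S8.2]{FL}. On $M$ they are transitive \cite{BBM}.

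\subsection{Deformations}
We work in two categories at once, and write CAT for either TOP or DIFF. A TOP flow is a continuous flow, and a DIFF flow is one generated by a smooth vector field. A \emph{CAT deformation} is a path in $\QG(M)$, which in the DIFF case must come from a smooth path of smooth vector fields. We write $\Phi\sim\Phi'$ if a CAT deformation joins $\Phi$ to $\Phi'$. The time changes of a flow form a convex set, so CAT time changes are CAT deformations.

\begin{construction}[Insertion]\label{insertion}
Let $E\times[0,1]$ be a CAT flow box, with $E$ a disc and the orbits vertical. Let $\varphi_s$ be a CAT isotopy from the identity to $\varphi$, supported in a compact subset of $\Int E$. Fix a smooth $\chi\colon[0,1]\to[0,1]$ equal to $0$ near $0$ and to $1$ near $1$. Replacing the vertical segments by the curves $t\mapsto(\varphi_{s\chi(t)}(p),t)$ gives a CAT path of flows. We say that the last of these is obtained by \emph{inserting} $\varphi$ in the box.
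\end{construction}

\subsection{Flowspaces}
A flow on $M$ is quasigeodesic if its lifted orbits have distinct endpoints in $S^2_\infty$ that vary continuously \cite[Theorem B]{FM}. A \emph{comparison map} for $\Phi\in\QG(M)$ is a continuous equivariant map $R\colon\tM\to T^1\bbH^3$ that sends each orbit into the oriented geodesic with the same endpoints. It moves points a bounded distance. It is \emph{monotone} if it maps each orbit homeomorphically onto that geodesic.

The following summarizes what we need from \cite{Cal,Fra13,Fra15,Fra18} and \cite[\S\S4, 5, 8--10, 13, 14]{FL}.

\begin{fact}\label{facts}
Let $\Phi\in\QG(M)$, and let $\nu\colon\tM\to P$ be the projection to the space of lifted orbits.
\begin{enumerate}
\item $P$ is a plane, and it compactifies equivariantly to a closed disc $\bP$. The endpoint maps extend continuously to $e^\pm\colon\bP\to S^2_\infty$. They differ at each point of $P$ and agree on $\partial\bP$.
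\item Call the components of fibers of $e^+$ and $e^-$ positive and negative \emph{sprigs}. Every sprig meets $\partial\bP$. Any two sprigs of the same sign are separated by a third. Sprigs of opposite sign share at most one point of $\partial\bP$.
\item Let $u\colon\bP\to A$ and $v\colon\bP\to B$ collapse the positive and the negative sprigs. Put $\delta=(u,v)$, so that $\delta$ embeds $\partial\bP$ as a circle $S\subset A\times B$. The pairs of sprigs whose traces on $\partial\bP$ meet or link form a closed disc $\bQ\subset A\times B$ with boundary $S$.
\item The flowspace of the quasigeodesic pseudo-Anosov flow $\Psi(\Phi)$ is equivariantly identified with $Q=\bQ-S$. The orbit $(a,b)$ runs from $e^-(b)$ to $e^+(a)$.
\item $\Phi$ has a monotone comparison map.
\end{enumerate}
\end{fact}

We also write $u,v$ for $u\nu,v\nu$. Let
\[
Y=\{(a,b)\in A\times B\mid e^+(a)\ne e^-(b)\}.
\]
Each point of $Y$ determines an oriented geodesic, and $\delta^{-1}(Y)=P$.

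By (2), $A$ and $B$ are dendrites \cite[Theorem 10.2]{Nadler}. So any $a,a'\in A$ are joined by a unique arc $[a,a']$, each of whose interior points separates them. Fix a basepoint $o\in\bbH^3$, give $S^2_\infty$ the angular metric at $o$, and set
\[
d(a,a')=\diam e^+([a,a']).
\]
Since $e^+\colon A\to S^2_\infty$ is constant on no arc, this is a metric inducing the topology of $A$. Its open balls $B(a,r)$ are connected, and
\begin{equation}\label{light}
\diam Z\le\diam e^+(Z)\quad\text{for every connected }Z\subset A.
\end{equation}
Define $d$ on $B$ in the same way, and use the maximum metric on $A\times B$. Moving $o$ changes $d$ by a bounded factor.

For $g\in\Gamma$ let $|g|$ be the distance from $o$ to $go$. For $w\in T^1\bbH^3$ let $|w|$ be the distance from $o$ to the basepoint of $w$. Let $\tau(w)$ be the signed position of $w$ along its geodesic, measured from the point nearest to $o$. Trigonometry gives $\tanh\tau(w)=\tanh|w|\cos\theta$, where $\theta$ is the angle between $w$ and the outward radial direction. Hence $\tanh\tau$ is Lipschitz on $T^1\bbH^3$. If $R$ is monotone, then $(\nu,\tau R)\colon\tM\to P\times\bbR$ is a homeomorphism.

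\begin{lemma}\label{determines}
Let $\Phi,\Phi'\in\QG(M)$ be CAT flows, and let $f\colon P'\to P$ be an equivariant local CAT homeomorphism that respects both endpoint maps. Then $\Phi$ and $\Phi'$ are isotopic, and $\Phi\sim\Phi'$.
\end{lemma}

\begin{proof}
In the coordinates just described, $f\times\mathrm{id}$ is an equivariant local homeomorphism of $\tM$. It descends to a covering $H\colon M\to M$ homotopic to the identity. So $H$ is a homeomorphism, and it respects oriented orbits.

In the DIFF case we \emph{smooth $H$ along orbits} as follows. The orbits of $\Phi$ carry an affine structure. Use it and a partition of unity to approximate $H$ by a smooth map covering $f$. Then average this map over a short time interval of $\Phi'$. If the approximation is close enough, the average has positive derivative along orbits and is a diffeomorphism.

By \cite{GMT,Gabai}, $H$ is CAT isotopic to the identity. Conjugate by the isotopy and change time.
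\end{proof}

\subsection{Embeddings near the inclusion}
In statements about sequences, ``near $K$'' means on a neighborhood of $K$ that does not depend on $n$, and we discard finitely many $n$ when convenient.

\begin{fact}[{Edwards--Kirby \cite[Theorem 5.1]{EK}}]\label{EK}
Let $O$ be an open neighborhood of a compact set $K$ in a manifold, and let $Z$ be closed. Let $f_n$ be embeddings of $O$ that converge to the inclusion and are the identity near $Z$. Then there are isotopies $\varphi_{n,s}$ starting at the identity, converging uniformly to the identity, and supported in a fixed compact subset of $O-Z$, such that $\varphi_{n,1}=f_n$ near $K$.
\end{fact}

A homeomorphism between smooth surfaces can be approximated by diffeomorphisms, without change near a closed set near which it is already a diffeomorphism \cite{Munkres}. A compactly supported diffeomorphism of the plane is smoothly isotopic to the identity with compact support \cite{Smale}.

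It follows that on a surface the isotopies in Fact~\ref{EK} may be taken smooth when the $f_n$ are, even if the smooth structure depends on $n$. To see this, fix $n$, subdivide the isotopy finely, and approximate by diffeomorphisms at the division points. Consecutive ones differ by a diffeomorphism that is $C^0$-close to the identity. Apply Fact~\ref{EK} and approximation at the vertices, and then the edges, of a fine triangulation. This factors the difference into three diffeomorphisms, each supported in disjoint small discs. Each factor is smoothly isotopic to the identity within its discs.

\part{The product of the sprig spaces}

\section{Stability of the data at infinity}\label{s:stable}

The \emph{data} of $\Phi\in\QG(M)$ is $\cD(\Phi)=(A,B,S,e^\pm)$, together with the action of $\Gamma$. It determines $\bQ$. A \emph{morphism} $\cD(\Phi')\to\cD(\Phi)$ is a pair of continuous equivariant maps $A'\to A$ and $B'\to B$ that commute with the endpoint maps and whose product takes $S'$ into $S$.

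\begin{lemma}\label{bothways}
If there are morphisms in both directions between $\cD(\Phi)$ and $\cD(\Phi')$, then both are isomorphisms.
\end{lemma}

\begin{proof}
The image of $S'$ is an invariant subcontinuum of $S$. It is not a point or an arc, because $\Gamma$ has no finite orbit in $S^2_\infty$. So it is $S$, and therefore $A'\to A$ and $B'\to B$ are onto. They are $1$-Lipschitz by \eqref{light}. The same holds in the other direction, and a surjective $1$-Lipschitz self-map of a compact metric space is an isometry.
\end{proof}

Fix $\epsilon_0>0$, small compared to $c$ and to the universal constants below.

\begin{definition}
A comparison map $R$ for $\Phi$ \emph{tracks} a flow $\Phi'$ on $\tM$ if the $R$-image of each $\Phi'$-orbit stays within $\epsilon_0$ of an orbit of the geodesic flow, after reparametrization by an increasing homeomorphism of $\bbR$. We do not require $\Phi'$ to be $\Gamma$-invariant.
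\end{definition}

Tracking will always be verified by the shadowing lemma for the geodesic flow. We use it in this form: given $\epsilon,t_0>0$, there is $\rho>0$ such that a bi-infinite concatenation of paths, each $\rho$-close to an orbit segment of length at least $t_0$, is $\epsilon$-close to an orbit. Closeness is again up to reparametrization.

\begin{lemma}\label{track}
Suppose that $R$ tracks $\Phi'$. Then the limits
\[
u'(x)=\lim_{t\to\infty}u(\Phi'^tx),\qquad v'(x)=\lim_{t\to-\infty}v(\Phi'^tx)
\]
exist and are continuous, and the $\Phi'$-orbit of $x$ runs from $e^-v'(x)$ to $e^+u'(x)$. There is a universal constant $C$ such that, if $|\tau R(x)|\le1$ and $t\ge0$, then
\begin{equation}\label{tail}
d\big(u(\Phi'^tx),u'(x)\big)\le Ce^{-|R(\Phi'^tx)|}.
\end{equation}
The same estimate holds for $v$ and $t\le0$.
\end{lemma}

\begin{proof}
Let $\ell(s)$ be the tracking orbit, parametrized so that $\tau(\ell(s))=s$. If $|\tau R(x)|\le1$, then the forward orbit of $x$ is matched with parameters $s\ge-2$.

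Let $w$ be within $\epsilon_0$ of $\ell(s)$, where $s\ge-2$. Seen from the basepoint of $\ell(s)$, the forward endpoints of $w$ and $\ell$ are $O(\epsilon_0)$ apart. When $|\ell(s)|\ge3$, both make a definite angle with the direction to $o$, by the formula for $\tanh\tau$. Hence, seen from $o$, they are $O(e^{-|w|})$ apart. When $|\ell(s)|<3$ this bound is trivial.

We have $|\ell(s')|\ge|\ell(s)|-2$ for $s'\ge s\ge-2$. So the image under $e^+u$ of the forward orbit of $\Phi'^tx$ has diameter $O(e^{-|R(\Phi'^tx)|})$. This half-orbit is connected, and \eqref{light} gives both the limit and \eqref{tail}. Every orbit has a point where $\tau R=0$, so \eqref{tail} with $t$ large also gives continuity. The argument for $v$ is symmetric.
\end{proof}

\begin{lemma}\label{morphism}
If $R$ tracks the lift of a flow $\Phi'$ on $M$, then $\Phi'$ is quasigeodesic, and $(u',v')$ induces a morphism $\cD(\Phi')\to\cD(\Phi)$.
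\end{lemma}

\begin{proof}
The endpoints of $\Phi'$ are distinct and continuous, so $\Phi'$ is quasigeodesic. The map $u'$ descends to an equivariant map $P'\to A$ lifting the positive endpoint map. Applying \eqref{light} to small half-discs at points of $\partial\bP'$ shows that it extends continuously to $\bP'$. It is constant on positive sprigs, again by \eqref{light}. The same holds for $v'$.

Let $p_k\in P'$ tend to $\partial\bP'$, and choose $x_k$ on the orbit $p_k$ with $\tau R(x_k)=0$. Then $|R(x_k)|\to\infty$. So the $\Phi$-orbits of the $x_k$ leave every compact subset of $P$, and $\delta(x_k)$ accumulates only on $S$. By \eqref{tail}, so does $(u',v')(p_k)$.
\end{proof}

\begin{proposition}\label{stable}
The set $\QG(M)$ is open. Flows in the same connected component of $\QG(M)$ have isomorphic data, and every morphism between their data is an isomorphism.
\end{proposition}

\begin{proof}
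Let $R$ be a monotone comparison map for $\Phi$. If $\Phi'$ is close to $\Phi$, cut its orbits into segments of unit time. The shadowing lemma shows that $R$ tracks $\Phi'$, with an error as small as we please. So $\Phi'$ is quasigeodesic.

Projecting $R(x)$ to the geodesic of the $\Phi'$-orbit of $x$ gives a comparison map $R'$ for $\Phi'$. It is uniformly close to $R$, so it tracks $\Phi$. Lemmas~\ref{morphism} and~\ref{bothways} show that $\cD(\Phi')\cong\cD(\Phi)$. The isomorphism class is thus locally constant. The last assertion follows from Lemma~\ref{bothways}.
\end{proof}

\section{Bigons}\label{s:bigons}

Fix the data $(A,B,S,e^\pm)$ of a quasigeodesic flow.

\begin{definition}
A \emph{disc map} is a continuous map $\delta=(u,v)\colon\bP\to A\times B$ on a closed disc $\bP=P\sqcup S$, equal to the inclusion on $S$, such that $u$ and $v$ have connected fibers.

For $z\in A\times B$ and $0<r<r'$, the \emph{count} $N_\delta(z,r,r')$ is the number of components of $\delta^{-1}B(z,r')$ that meet $\delta^{-1}B(z,r)$.
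\end{definition}

Counts are finite by compactness. They can be computed in $P$, since removing $S$ does not disconnect a connected open subset of $\bP$. Preimages of connected sets under $u$ or $v$ are connected. Every fiber of $u$ or $v$ meets $S$, so
\begin{equation}\label{maxp}
u(E)=u(\partial E)\quad\text{and}\quad v(E)=v(\partial E)\quad\text{for every closed disc }E\subset\bP.
\end{equation}
Continua with linked traces on $S$ must meet, so $\delta(\bP)\supset\bQ$.

A \emph{bigon} is a closed disc $E\subset P$ whose boundary is divided into two arcs $\alpha$ and $\beta$, its \emph{sides}. It is \emph{essential} if it contains a point $p$ with $u(p)\notin u(\alpha)$ and $v(p)\notin v(\beta)$.

\begin{lemma}\label{winding}
Let $I\subset A$ and $J\subset B$ be open. Let $q,q'\in P$ be joined in $P$ by arcs $\alpha\subset u^{-1}(I)$ and $\beta\subset v^{-1}(J)$.
\begin{enumerate}
\item If $\alpha$ and $\beta$ bound a bigon containing a point $p$ with $u(p)\notin I$ and $v(p)\notin J$, then $q$ and $q'$ lie in different components of $\delta^{-1}(I\times J)$.
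\item If $q$ and $q'$ lie in different components and $\alpha\cap\beta$ is finite, then subarcs of $\alpha$ and $\beta$ bound a bigon containing such a point.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that a path $\gamma$ joins $q$ to $q'$ in $\delta^{-1}(I\times J)$. The cycle $\alpha-\gamma$ misses the $u$-fiber of $p$, which connects $p$ to $S$. So it does not wind around $p$. Neither does $\beta-\gamma$. But $\alpha-\beta$ does.

(2) By Mayer--Vietoris, $\alpha-\beta$ is nonzero in the homology of $P\cap(u^{-1}(I)\cup v^{-1}(J))$. It therefore winds around a point $p\in P$ outside this open set. Cut $\alpha$ at the points of $\alpha\cap\beta$, and close up each piece along $\beta$. This writes $\alpha-\beta$ as a sum of boundaries of bigons, one of which contains $p$.
\end{proof}

\subsection{Tightening a bigon}
The next lemma is the two-dimensional content of pruning.

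\begin{lemma}\label{tighten}
Let $E$ be a bigon. Let $\mu$ be an arc that joins the common endpoints of its sides and divides it into discs $E^\alpha\supset\alpha$ and $E^\beta\supset\beta$. Let $\varphi$ be a homeomorphism with compact support in $\Int E$, and suppose that
\[
u(\varphi(E^\alpha))\subset B(a,\eta),\qquad v(E^\beta)\subset B(b,\eta).
\]
Then $\delta'=(u\varphi,v)$ is a disc map, and whenever $r+3\eta<r'-3\eta$,
\[
N_{\delta'}(z,r,r')\le N_\delta(z,r+3\eta,r'-3\eta).
\]
Write $z=(x,y)$. The inequality is strict if $B((a,b),\eta)\subset B(z,r)$ and some $p\in E$ has $u(p)\notin B(x,r')$ and $v(p)\notin B(y,r')$.
\end{lemma}

\begin{proof}
Clearly $\delta'$ is a disc map, and $\delta'=\delta$ outside $\Int E$.

\textbf{Claim 1:} Each $p\in E$ is joined to $\partial E$ in $\delta'^{-1}B(\delta'(p),3\eta)$.

Suppose that $p\in E^\alpha$. Follow a path from $p$ to $S$ in $v^{-1}B(v(p),\eta)$ until it first meets $\alpha\cup\mu$. If it stops on $\mu$, then $d(v(p),b)<2\eta$, and we continue along $\mu$ to an endpoint. Throughout, $u\varphi$ stays in $B(a,\eta)$. For $p\in E^\beta$, exchange the roles of $u\varphi$ and $v$.

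\textbf{Claim 2:} Points outside $\Int E$ that are joined by a path $\gamma$ in $\delta^{-1}B(z,r'-3\eta)$ are joined in $O=\delta'^{-1}B(z,r')$.

Only finitely many excursions of $\gamma$ into $\Int E$ meet the support of $\varphi$. So we may assume that $\gamma$ lies in $E$ and has its ends on $\partial E$.

If an end lies on $\alpha$, then $d(a,x)<r'-2\eta$. So $\gamma$, followed from this end until it first meets $\mu$, stays in $O$. If it does meet $\mu$, then also $d(b,y)<r'-2\eta$, and hence $\mu\subset O$.

If an end lies on $\beta$, then $d(b,y)<r'-2\eta$. So $\varphi^{-1}\gamma$, followed from this end until it first meets $\mu$, stays in $O$. If it does meet $\mu$, then also $d(a,x)<r'-2\eta$, and again $\mu\subset O$.

Thus either one of these paths joins the two ends in $O$, or both ends are joined in $O$ to $\mu\subset O$. This proves the claim.

By Claim 1, each component counted on the left contains a point outside $\Int E$ that $\delta$ maps into $B(z,r+3\eta)$. Choose one, and pass to the component containing it that is counted on the right. By Claim 2 this assignment is injective.

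Under the last hypothesis, Lemma~\ref{winding}(1) puts the endpoints of $\mu$ in different components counted on the right. Since $\mu\subset O$, Claim 2 shows that at most one of these is in the image.
\end{proof}

\subsection{Sequences without bigons}

\begin{definition}
Let $\delta_n\colon\bP_n\to A\times B$ be disc maps. A \emph{limit bigon} $(a,b,T)$ is a choice of bigons $E_n\subset P_n$, along a subsequence, such that
\[
u_n(\alpha_n)\to\{a\},\qquad v_n(\beta_n)\to\{b\},\qquad\delta_n(E_n)\to T
\]
in the Hausdorff metric. Its \emph{corner} is $(a,b)$. It is \emph{essential} if $T$ is not contained in the \emph{cross} $(\{a\}\times B)\cup(A\times\{b\})$.
\end{definition}

\begin{proposition}\label{nearhomeo}
Suppose that $(\delta_n)$ has no essential limit bigon.
\begin{enumerate}
\item For each $\epsilon>0$ there is $\eta>0$ such that, for large $n$, points with $\eta$-close images under $\delta_n$ are joined by a path whose image has diameter at most $\epsilon$.
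\item There are homeomorphisms $h_n\colon\bQ\to\bP_n$ such that $\delta_nh_n$ converges uniformly to the inclusion.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Otherwise, along a subsequence, there are $q_n,q_n'\in P_n$ whose images tend to a common point $z=(a,b)$ and which lie in different components of $\delta_n^{-1}B(z,\epsilon/2)$. Join them by polygonal arcs in general position, lying in $u_n^{-1}B(a,\eta_n)$ and $v_n^{-1}B(b,\eta_n)$, with $\eta_n\to0$. Lemma~\ref{winding}(2) gives an essential limit bigon.

(2) Draw a fine honeycomb $G$ in $\bQ$. By this we mean a graph containing $S$, with vertices of valence at most three and small disc faces, such that deleting any closed face from $G$ leaves a connected set that meets $S$.

Let $n$ be large. Since $\delta_n(\bP_n)\supset\bQ$, we can lift a fine subdivision of $G$ vertex by vertex, and connect the lifts using (1). This gives a map $h\colon G\to\bP_n$ with $\delta_nh$ as close to the inclusion as we like. We may take $h$ to be the identity on $S$ and to send $G-S$ into $P_n$.

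Divide $G$ into small vertex stars and the middle parts of edges. For large $n$, disjoint pieces have disjoint images. Replace the image of each middle part by an arc inside it that meets the images of the two adjacent stars only at its endpoints. In the image of each star, take a minimal tree joining the resulting attaching points, keeping the part that lies in $S$. There are at most three attaching points. So the union is an embedded copy of $G$, and we may assume that $h$ is an embedding with $h(S)=S$.

The image of the boundary of a face bounds a disc. By the connectivity assumption, the interior of this disc misses $h(G)$. The Schoenflies theorem now extends $h$ to a homeomorphism $\bQ\to\bP_n$. By \eqref{maxp}, $\delta_nh$ has small oscillation on every face. Taking finer and finer honeycombs proves (2).
\end{proof}

\begin{corollary}\label{fixed}
A quasigeodesic pseudo-Anosov flow is isotopic to its straightening.
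\end{corollary}

\begin{proof}
We use the standard structure of the stable and unstable foliations of $P$ \cite{BM}. The map $u$ is constant on stable leaves, and $v$ is constant on unstable leaves. Through any $p\in P$ there are properly embedded lines, in the stable and the unstable leaf, which cross at $p$ and meet nowhere else.

If $p$ made a bigon essential, then $\alpha$ would miss the first line and $\beta$ the second. Their endpoints would lie in a single quadrant. Joining them there shows that $\alpha-\beta$ does not wind around $p$, a contradiction. So Proposition~\ref{nearhomeo} applies to the constant sequence $\delta$. It shows that $\delta$ has connected fibers and image $\bQ$.

Suppose that some fiber is not a point. In a product chart, it then projects onto an interval along one of the two foliations. So one of the endpoint maps, say $e^+$, is constant on a connected open set $O$. Choose $p\in O$ with dense $\Gamma$-orbit. The elements $g$ with $gp\in O$ fix $e^+(O)$, so they generate an infinite cyclic group. Hence the connected set $e^-(O)$ is countable. It is therefore a single point, fixed by this group, and the geodesic of $p$ is an axis.

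The translates of an axis form a closed discrete set of geodesics. But they are dense in the connected set $(e^+,e^-)(P)$, which is impossible. So $\delta\colon P\to Q$ is a homeomorphism, and Lemma~\ref{determines} applies.
\end{proof}

\part{Unfolding quasigeodesic flows}

\section{Finding a bigon that does not return}\label{s:find}

\subsection{Minimizing sequences}
Fix a component of $\QG(M)$, with data $\cD=(A,B,S,e^\pm)$. A \emph{marking} of a flow in this component is an isomorphism from its data to $\cD$. A marked flow has a disc map. All counts are taken in one fixed metric on $A\times B$.

Let $\Omega$ be the space of triples $(z,r,r')$ with $0<r<r'$. For a marked flow $\Phi$ with disc map $\delta$, let $F(\Phi)$ be the closure of
\[
\{(\omega,k)\in\Omega\times\mathbb Z_{\ge0}\mid k\le N_\delta(\omega)\}.
\]
Under Kuratowski convergence, the closed subsets of $\Omega\times\mathbb Z_{\ge0}$ form a compact metrizable space, in which inclusion is a closed relation.

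Fix a marked CAT flow $\Phi$, with disc map $\delta$. Consider all limits $\lim F(\Phi_n)$ that are contained in $F(\Phi)$, where the $\Phi_n\sim\Phi$ are marked. These form a nonempty compact family. By Zorn's lemma it has a member $F$ that is minimal under inclusion. We call a sequence of marked flows $\Phi_n\sim\Phi$ with $F(\Phi_n)\to F$ \emph{minimizing}. This section and the next prove:

\begin{theorem}\label{nobigons}
The disc maps $\delta_n$ of a minimizing sequence have no essential limit bigon.
\end{theorem}

For now we use only the inclusion $F\subset F(\Phi)$. It gives, for all small $\epsilon>0$,
\begin{equation}\label{bound}
\limsup_{n\to\infty}N_{\delta_n}(z,r,r')\le N_\delta(z,r+\epsilon,r'-\epsilon)<\infty.
\end{equation}

\subsection{Cutting}
Let $(a,b,T)$ be a limit bigon, given by bigons $E_n$. A \emph{sub-bigon} is a limit bigon given, along a further subsequence, by bigons $E_n'\subset E_n$. The projections $T_A$ and $T_B$ of $T$ are continua. By \eqref{maxp} they are the limits of $u_n(\beta_n)$ and $v_n(\alpha_n)$, so
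\begin{equation}\label{sides}
T_A\times\{b\}\subset T,\qquad\{a\}\times T_B\subset T.
\end{equation}
Each statement below also holds with $A$ and $B$ exchanged, and for any basepoint $o$.

\begin{lemma}\label{cut}
Let $p_n,p_n'\in E_n$ satisfy $u_n(p_n)\to x$ and $u_n(p_n')\to x'$. Let $a'\ne a$ be an interior point of $[x,x']$. Then there is a sub-bigon with corner $(a',b)$ that contains exactly one of $p_n$ and $p_n'$. If $p_n'\in\alpha_n$, it contains $p_n$.
\end{lemma}

\begin{proof}
For large $n$, the set $u_n^{-1}(a')$ separates $p_n$ from $p_n'$. Choose a ball about $a'$, of radius less than $1/n$, that misses $u_n(\alpha_n\cup\{p_n,p_n'\})$. Take a compact subsurface neighborhood of $u_n^{-1}(a')\cap E_n$ in $E_n$ that maps into this ball. Some component of its frontier separates $p_n$ from $p_n'$ in $E_n$. By \eqref{maxp} this is not a circle, so it is an arc with ends on $\beta_n$. Let $E_n'$ be the side of this arc away from $\alpha_n$.
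\end{proof}

We call this \emph{cutting at $a'$}. In particular, let $(x,y)\in T$, and let $a'$ and $b'$ be interior points of $[a,x]$ and $[b,y]$. Two cuts give an essential sub-bigon $(a',b',T')$ with $(x,y)\in T'$.

\begin{lemma}\label{inY}
Every essential limit bigon has an essential sub-bigon with $T\subset Y$.
\end{lemma}

\begin{proof}
We first show that $T-Y$ lies in the cross, for any limit bigon. Let $p_n\in E_n$ with $\delta_n(p_n)\to z\notin Y$. By \eqref{bound}, $z$ lies in the image of $\delta$. So $z\in S$, and $\delta^{-1}(z)$ is a single point.

Given $r'$, it follows that $N_\delta(z,2r,r'-r)=1$ for small $r$. By \eqref{bound}, for large $n$ a path in $\delta_n^{-1}B(z,r')$ joins $p_n$ to the point $z\in S=\partial\bP_n$. This path crosses $\partial E_n$. As $r'$ is arbitrary, $z$ lies in the cross.

Now cut to obtain three nested essential limit bigons whose corners differ pairwise in both coordinates. Their crosses have no common point, so the smallest has $T\subset Y$.
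\end{proof}

\begin{lemma}\label{trim}
Let $(a,b,T)$ be essential. Let $x_*\in A$, $0\le r_0\le d(a,x_*)$, and $\epsilon>0$. Then there is an essential sub-bigon $(a',b',T')$ with
\[
d(a',x_*)\ge r_0,\qquad d(b',b)<\epsilon,\qquad T'_A\subset B(a',\epsilon)\cup B(x_*,r_0+\epsilon).
\]
\end{lemma}

\begin{proof}
Call a point of a limit bigon \emph{deep} if each of its coordinates is more than $r$ from that of the corner. Fix $r<\epsilon/5$ so that $T$ has a deep point.

By \eqref{bound}, we can cover each $\bP_n$ by a uniformly bounded number of connected sets whose images have diameter less than $r$. Call these \emph{pieces}. The \emph{weight} of a limit bigon is the number of pieces contained in $E_n$, made constant by passing to a subsequence. If $p_n\in E_n$ and $\delta_n(p_n)$ tends to a deep point, then a piece containing $p_n$ eventually misses $\partial E_n$, and so lies in $E_n$.

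Consider the sub-bigons that have a deep point and a corner $(a',b)$ with $d(a',x_*)\ge r_0$. Let $(a',b,T^1)$ be one of least weight. Cut it at a point $b'$ between $b$ and the second coordinate of a deep point, with $r<d(b,b')<\epsilon$. This gives an essential sub-bigon $(a',b',T')$.

Suppose that $x\in T'_A$ has $d(x,a')\ge\epsilon$ and $d(x,x_*)\ge r_0+\epsilon$. The arc $[x,a']$ lies in $T'_A$. Choose $x'$ on it with $d(x,x')=3r$, and $x''\in[x,x']$ with $d(x,x'')=3r/2$. By \eqref{sides}, $(x,b')$ and $(x',b')$ lie in $T'$, and they are deep points of $T^1$.

Choose sequences converging to these two points, and cut $T^1$ at $x''$. The sequence that is kept converges to a deep point for the new corner $(x'',b)$, and $d(x'',x_*)\ge r_0$. A piece containing the other sequence is lost. This contradicts the minimality of the weight.
\end{proof}

\subsection{Avoiding long returns}
Suppose that $o$ lies on the geodesic from $\xi^-$ to $\xi^+$. Let $U$ be the closed cap of radius $\pi/6$ about $\xi^+$, and let
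\[
\Gamma^\pm=\{g\in\Gamma-\{1\}\mid\angle_o(g^{-1}o,\xi^\mp)\le\pi/6\}.
\]
For $g\in\Gamma^+$ and $\xi\in U$, the angle $\theta=\angle_o(g^{-1}o,\xi)$ is at least $2\pi/3$. So the ray from $o$ to $g\xi$ passes within distance $1$ of $go$. The derivative of $g$ at $\xi$ has norm $(\cosh|g|-\sinh|g|\cos\theta)^{-1}$. Hence $g|_U$ has Lipschitz constant at most
\begin{equation}\label{contract}
\min\{2e^{-|g|},\lambda\},\qquad\text{where }\lambda=1/\cosh c<1.
\end{equation}

The next argument is in the spirit of Schmidt's games \cite{Schmidt}.

\begin{lemma}\label{game}
For each $K\ge1$ there is $L$, depending only on $K$ and $c$, with the following property. Let $0<l\le e^{-2L}$, let $V\subset U$ be a cap of diameter at most $Kl$, and let $\gamma\subset A$ be an arc with $\diam e^+(\gamma)\ge l$. Then some $a'\in\gamma$ satisfies $e^+(a')\notin gV$ for all $g\in\Gamma^+$ with $|g|\ge L$.
\end{lemma}

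\begin{proof}
Let $L\ge1$, and let $Z\subset S^2_\infty$ have diameter at most $e^{-(k+1)L}$. Consider the $g\in\Gamma^+$ with $kL\le|g|<(k+1)L$ for which $gU$ meets $Z$. The points $go$ lie within distance $3$ of a single geodesic segment of length $L+2$. So there are at most $mL$ such $g$, where $m$ depends only on $c$. Choose $L$ with $4K(mL+1)\le e^L$.

Put $l_k=le^{-(k-1)L}$, so that $l_k\le e^{-(k+1)L}$. We construct arcs $\gamma\supset\gamma_1\supset\gamma_2\supset\cdots$ with $\diam e^+(\gamma_k)=l_k$. Given $\gamma_k$, at most $mL$ of the caps $gV$ with $g\in\Gamma^+$ and $kL\le|g|<(k+1)L$ meet $e^+(\gamma_k)$. By \eqref{contract}, each has diameter at most $2Ke^{-L}l_k$.

Distance from a suitable point maps $e^+(\gamma_k)$ onto $[0,l_k]$. It maps these caps to intervals of total length at most $l_k/2$. Some complementary interval therefore has length at least $l_k/(2mL+2)>l_{k+1}$. So we can choose $\gamma_{k+1}$ with image missing all these caps. Take $a'\in\bigcap\gamma_k$.
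\end{proof}

\begin{proposition}\label{site}
Suppose that $(\delta_n)$ has an essential limit bigon. Then there is $z_*\in Y$ with the following property. Put $o$ on the geodesic of $z_*$, and use this geodesic to define $\Gamma^\pm$. Every neighborhood of $z_*$ contains $T$ for some essential limit bigon $(a,b,T)$ such that
\begin{equation}\label{noreturn}
\begin{aligned}
(\{a\}\times T_B)\cap gT&=\emptyset\quad\text{for all }g\in\Gamma^+,\\
(T_A\times\{b\})\cap gT&=\emptyset\quad\text{for all }g\in\Gamma^-.
\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
With $r_0=0$, Lemma~\ref{trim} gives $\diam T'_A\le4\epsilon$. Start from Lemma~\ref{inY} and trim alternately in the two factors. We obtain nested essential limit bigons that shrink to a point $z_*=(x_*,y_*)\in Y$. Move $o$ to its geodesic.

Choose $\kappa>0$ with $\lambda(1+\kappa)\le1-3\kappa$, and let $L$ be given by Lemma~\ref{game} for $K=8/\kappa^2$. Choose $\epsilon_1<\min\{e^{-2L},\kappa/10\}$ so small that $B(z_*,\epsilon_1)$ lies in the given neighborhood and is moved off itself by each of the finitely many $g$ with $|g|<L$ and $gz_*\ne z_*$. Take an essential limit bigon $(a,b,T)$ in this ball. After cutting, $a\ne x_*$ and $b\ne y_*$.

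\emph{Step 1: moving the corner outward.} Apply Lemma~\ref{trim} with $r_0=d(a,x_*)$ and $\epsilon$ small. After renaming, the first of the following inequalities holds:
\begin{equation}\label{outward}
\max_{x\in T_A}d(x,x_*)<(1+\kappa)d(a,x_*),\qquad\max_{y\in T_B}d(y,y_*)<(1+\kappa)d(b,y_*).
\end{equation}
Trimming in the other factor gives the second. This shrinks $T$ and moves $a$ as little as we like, so the first persists.

\emph{Step 2: bounding the shape.} Let $(x_1,y_1)$ maximize $d(x,a)\,d(y,b)$ on $T$. Put $r_A=d(x_1,a)$ and $r_B=d(y_1,b)$, which are positive. Choose $a'\in[a,x_1]$ and $b'\in[b,y_1]$ with
\[
\kappa r_A/2\le d(a,a')\le\kappa r_A,\qquad\kappa r_B/2\le d(b,b')\le\kappa r_B,
\]
and cut to get an essential sub-bigon $(a',b',T')$. If $x\in T'_A$, then $(x,b')\in T$ by \eqref{sides}, so maximality gives $d(x,a)\le2r_A/\kappa$. Thus $e^+(T'_A)$ lies in the cap $V\subset U$ of radius $2r_A/\kappa$ about $e^+(a)$.

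This cap does not depend on the choice of $a'$ and $b'$. The allowed points $a'$ form an arc whose image has diameter at least $l=\kappa r_A/2$. By Lemma~\ref{game} we may choose $a'$ so that $a'\notin gT'_A$ for all $g\in\Gamma^+$ with $|g|\ge L$. Choose $b'$ in the same way.

\emph{Step 3: short returns.} Let $g\in\Gamma^+$ with $|g|<L$. If $gz_*\ne z_*$, then $gT'$ misses $B(z_*,\epsilon_1)$, which contains $\{a'\}\times T'_B$. Suppose that $gz_*=z_*$. By \eqref{outward} we have $r_A\le3d(a,x_*)$. So for $x\in T'_A$, \eqref{contract} and \eqref{outward} give
\[
d(gx,x_*)\le\lambda\,d(x,x_*)<(1-3\kappa)\,d(a,x_*)\le d(a',x_*).
\]
Again $a'\notin gT'_A$. This proves the first half of \eqref{noreturn} for $(a',b',T')$, and the second is symmetric.
\end{proof}

\section{Pruning}\label{s:prune}

We now prove Theorem~\ref{nobigons}. Suppose that a minimizing sequence has an essential limit bigon. Take $z_*$ and $o$ from Proposition~\ref{site}, and let $w_*$ be the unit vector at $o$ along the geodesic of $z_*$. Let $R_n$ be a monotone comparison map for $\Phi_n$. Fix $\rho>0$, sufficiently small in terms of $c$ and $\epsilon_0$.

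\subsection{The pruned flows}
Choose an essential limit bigon $(a,b,T)$ that satisfies \eqref{noreturn} and lies very close to $z_*$, and pass to its subsequence. Over $E_n$, the surface $\tau R_n=0$ is then mapped by $R_n$ into the open $\rho$-ball about $w_*$. Choose a thin CAT flow box $W_n=E_n\times[0,1]\subset\tM$ close to this surface, so that $R_n(W_n)$ lies in the same ball. The translates of $W_n$ are pairwise disjoint.

Choose an arc $\mu_n$ close to $\beta_n$, dividing $E_n$ as in Lemma~\ref{tighten}. Choose a CAT homeomorphism $\varphi_n$, compactly supported in $\Int E_n$, that pushes $E_n^\alpha$ close to $\alpha_n$. We do this so that
\[
u_n(\varphi_n(E_n^\alpha))\to\{a\},\qquad v_n(E_n^\beta)\to\{b\}.
\]
There is a compactly supported CAT isotopy from the identity to $\varphi_n$. For $\Sigma\subset\Gamma$, let $\Phi_n^\Sigma$ be the flow on $\tM$ obtained by inserting $g\varphi_ng^{-1}$ in $gW_n$ for each $g\in\Sigma$. We drop the index $n$ when it plays no role.

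An orbit of $\Phi^\Sigma$ alternates between passages through translates of $W$ and segments of $\Phi$-orbits. The former have $R$-images of diameter at most $2\rho$. The latter map to geodesic segments of length at least $c-2\rho$, since a $\Phi$-orbit never returns to a box that it has left. By the shadowing lemma, $R$ tracks $\Phi^\Sigma$. As $\epsilon_0$ is small compared to $c$, an orbit of $\Phi^\Sigma$ passes through each box at most once.

The same reasoning applies at every stage of the insertion. By Lemma~\ref{morphism} and Proposition~\ref{stable}, $\Phi_n^\Gamma$ therefore descends to a marked flow $\Phi_n'\sim\Phi_n$. Let $\delta_n'$ be its disc map.

\subsection{Reduction to finitely many boxes}
Let $\delta^\Sigma=(u^\Sigma,v^\Sigma)$ be the pair of limits that Lemma~\ref{track} assigns to $\Phi^\Sigma$. We compare these maps on a common cross section.

Let $K_+$ be the union of the boxes $gW$ on which $\tau R$ takes a nonnegative value, and let $K_-$ be the union of the others. Both are closed. We have $\tau R<0$ on $K_-$. Since $\tanh\tau$ is Lipschitz and $\rho$ is small, $\tau R>-\min\{1,c/2\}$ on $K_+$. Along a $\Phi$-orbit, $\tau R$ increases by more than $c/2$ between boxes. So $K_-$ precedes $K_+$ on every $\Phi$-orbit. A partition of unity gives a continuous section of $\nu$ that passes strictly between them and on which $|\tau R|<1$.

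Near this section, $\Phi^\Sigma$ agrees with $\Phi$, so its orbits cross only in the positive direction. By tracking, each orbit does cross. Thus the section identifies all the flowspaces with $P$.

Suppose that $\Sigma$ contains every $g$ with $|g|\le t+1$. Starting on the section, the orbits of $\Phi^\Sigma$ and $\Phi^\Gamma$ agree, in each direction, at least until they first reach a point where $|R|\ge t$. Applying \eqref{tail} there gives
\begin{equation}\label{finite}
\sup_Pd(\delta^\Sigma,\delta^\Gamma)\le2Ce^{-t}.
\end{equation}
This estimate is uniform in $n$.

\subsection{One box at a time}
Fix a finite set $\Sigma_0\subset\Gamma$. Suppose that a $\Phi$-orbit passes through $W$ and later through $gW$. Applying $g^{-1}$, we see a geodesic that passes within $\rho$ of $g^{-1}o$ and later within $\rho$ of $w_*$. Hence $g\in\Gamma^+$. If the boxes are met in the other order, then $g\in\Gamma^-$.

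The sets $\delta_n(\varphi_n(E_n^\alpha))$ accumulate in $\{a\}\times T_B$, and the sets $\delta_n(E_n^\beta)$ accumulate in $T_A\times\{b\}$. So \eqref{noreturn} has two consequences for large $n$ and all $h\in\Sigma_0$:
\begin{itemize}
\item a $\Phi$-orbit leaving $hW$ over $h\varphi(E^\alpha)$ meets no later box indexed by $\Sigma_0$;
\item a $\Phi$-orbit entering $hW$ over $hE^\beta$ meets no earlier box indexed by $\Sigma_0$.
\end{itemize}

Let $\Sigma\subset\Sigma_0$ and $h\in\Sigma_0-\Sigma$. The $\Phi^\Sigma$-orbits through $hW$ form a copy of $hE$ in the flowspace of $\Phi^\Sigma$. By the two statements above, $u^\Sigma=u$ on $h\varphi(E^\alpha)$, and $v^\Sigma=v$ on $hE^\beta$.

Match the orbits of $\Phi^\Sigma$ and $\Phi^{\Sigma\cup\{h\}}$ that have the same distant past. This is a compactly supported homeomorphism of $P$, under which
\[
\delta^{\Sigma\cup\{h\}}=(u^\Sigma\circ h\varphi h^{-1},\,v^\Sigma).
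\]
So, by induction from $\delta_n^\emptyset=\delta_n$, each $\delta_n^\Sigma$ extends to a disc map. Moreover, adding $h$ is an instance of Lemma~\ref{tighten}, at the point $(ha,hb)$, with $\eta\to0$ as $n\to\infty$.

\subsection{The contradiction}
Choose $(x,y)\in T$ off the cross, and $r_0>0$ with $3r_0<\min\{d(a,x),d(b,y)\}$ in the metric used for counts. Put $\omega_0=((a,b),r_0,2r_0)$.

Given a small $\epsilon>0$, use \eqref{finite} to choose a finite $\Sigma_0\ni1$ such that $\delta_n^{\Sigma_0}$ is within $\epsilon/2$ of $\delta_n^\Gamma$ for all $n$. Add the elements of $\Sigma_0$ one at a time, beginning with $1$. For large $n$, Lemma~\ref{tighten} gives
\[
N_{\delta_n'}(z,r,r')\le N_{\delta_n^{\Sigma_0}}(z,r+\epsilon/2,r'-\epsilon/2)\le N_{\delta_n}(z,r+\epsilon,r'-\epsilon)
\]
whenever the right side is defined. On a fixed neighborhood of $\omega_0$ the second inequality is strict, because it is strict at the step that adds $1$.

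Pass to a subsequence so that $F(\Phi_n')$ converges to some $F'$. Since $\epsilon$ is arbitrary, $F'\subset F$. By \eqref{bound} there is a largest $k$ with $(\omega_0,k)\in F$. If $(\omega_0,k)$ were in $F'$, the strict inequality would put $(\omega_0,k+1)$ in $F$. So $F'\subsetneq F$, contrary to minimality. This proves Theorem~\ref{nobigons}.\qed

\section{Joining flows that are nearly straight}\label{s:join}

Let $\Psi$ be the straightening with flowspace $Q$. Use a monotone comparison map to identify $\tM$ with $Q\times\bbR$, so that the orbits of $\Psi$ are vertical.

\begin{definition}
Flows $\Phi_n$ on $M$ \emph{converge tamely} to $\Psi$ if the following holds for every compact $K\subset\tM$. There are homeomorphisms $J_n$ of $\tM$, converging locally uniformly to the identity, that take the oriented vertical segments in $K$ into oriented orbits of the lift of $\Phi_n$. We call the $J_n$ \emph{charts} over $K$.
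\end{definition}

We will conjugate flows by homeomorphisms. So in the DIFF case we let each $\Phi_n$ carry its own smooth structure on $M$, which is transported along with it. A chart pulls back the transverse smooth structure to any horizontal disc in $K$. By smoothing along orbits, as in Lemma~\ref{determines}, we may assume that the chart is smooth on a given box.

\begin{lemma}\label{tame}
After conjugation by homeomorphisms homotopic to the identity, a minimizing sequence converges tamely to $\Psi$.
\end{lemma}

\begin{proof}
Theorem~\ref{nobigons} and Proposition~\ref{nearhomeo} give homeomorphisms $h_n\colon\bQ\to\bP_n$ with $\delta_nh_n\to\mathrm{id}$. In the coordinates $(h_n^{-1}\nu_n,\tau R_n)\colon\tM\to Q\times\bbR$, the orbits of $\Phi_n$ are vertical, and $g\in\Gamma$ acts by
\[
g_n(q,t)=\big(h_n^{-1}gh_n(q),\ t+\theta_g(\delta_nh_n(q))\big).
\]
Here $\theta_g(z)=\tau(gw)-\tau(w)$ for any $w$ along the geodesic of $z\in Y$. In the coordinates of $\Psi$, the same formula holds without $h_n$ and $\delta_n$. Since $\delta_nh_n\circ h_n^{-1}gh_n=g\circ\delta_nh_n$, we see that $g_n\to g$ locally uniformly.

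As in the Ehresmann--Thurston principle, we construct maps $H_n\to\mathrm{id}$ with $H_ng=g_nH_n$, injective on each member of a fixed open cover. Cover $M$ by finitely many closed balls, each inside a larger embedded ball. Suppose that $H_n$ is defined near the preimage $K$ of the first few. Lift the next ball and its enlargement to $O\subset O'$. Near $K\cap O'$ the $H_n$ are embeddings, so by Fact~\ref{EK} they agree there with homeomorphisms that converge to the identity. Use these to define $H_n$ near $O$, and extend equivariantly.

At the end, $H_n$ descends to a covering of closed manifolds that is an isomorphism on fundamental groups. So it is a homeomorphism. Pulling back $\Phi_n$ by it gives flows with charts $J_n=H_n^{-1}$.
\end{proof}

\begin{lemma}\label{smallinsertion}
Let $\Phi_n$ be CAT flows converging tamely to $\Psi$. Let $W=D\times I\subset Q\times\bbR$ be a compact box that embeds in $M$, and let $J_n$ be charts over a neighborhood of $W$. Let $\varphi_{n,s}$ be CAT isotopies of $D$ that start at the identity, converge uniformly to the identity, and are supported in a fixed compact subset of $\Int D$. Then inserting $\varphi_{n,1}$ in $J_n(W)$ is a CAT deformation for large $n$, and the new flows converge tamely to $\Psi$.
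\end{lemma}

\begin{proof}
Only finitely many lifts $gJ_n(W)$ affect a given compact set. Choose charts $J_n'$ over a much larger compact set. In these charts, the first such lift is a box between two graphs, and its product coordinates converge. Extend these coordinates upward by vertical translation.

Let $\sigma_n$ be the homeomorphism given by $(p,t)\mapsto(\varphi_{n,\chi(t)}(p),t)$ in the box, by $\varphi_{n,1}\times\mathrm{id}$ above it, and by the identity elsewhere. Then $\sigma_n\to\mathrm{id}$, and the $J_n'\sigma_n$ are charts for the flow with this one insertion made. Repeat for the remaining lifts, which are disjoint from the first. This proves tame convergence.

The same argument applies with $\varphi_{n,s_n}$ in place of $\varphi_{n,1}$, for any sequence $s_n$. The orbits of a tamely convergent sequence can be cut into segments uniformly close to unit vertical segments. So they are eventually tracked by the comparison map of $\Psi$. Hence for large $n$, every stage of the insertion is quasigeodesic.
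\end{proof}

\begin{proposition}\label{join}
If the CAT flows $\Phi_n$ and $\Phi_n'$ both converge tamely to $\Psi$, then $\Phi_n\sim\Phi_n'$ for large $n$. In the DIFF case, this is understood after undoing the conjugations of Lemma~\ref{tame}.
\end{proposition}

\begin{proof}
Let $D\times I$ be a small open box, with charts $J_n$ and $J_n'$ for the two sequences over a neighborhood of its closure. A \emph{local matching} on this box is a sequence of CAT embeddings $f_n\colon D\to Q$ converging to the inclusion. We regard it as taking the local orbit of $\Phi_n'$ labeled $p$ by $J_n'$ to the local orbit of $\Phi_n$ labeled $f_n(p)$ by $J_n$. This notion is independent of the charts, because changes of chart converge. A \emph{matching} on an open subset of $M$ is a cover by local matchings which, near each point of an overlap, define the same correspondence of local orbits for all large $n$.

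We will build a matching on all of $M$, making finitely many insertions in $\Phi_n$ as in Lemma~\ref{smallinsertion}. Cover $M$ by finitely many small compact boxes. Suppose that we have a matching on a neighborhood $O$ of the union $K$ of the first few. Write the next box as $D_0\times[0,1]$. Choose discs $D_0\Subset D_1\Subset D_2$ such that a neighborhood of $D_2\times[0,1]$ embeds in $M$, and take charts over this neighborhood.

Choose a fine subdivision $0=t_0<\dots<t_m=1$ and a much smaller $\epsilon>0$. Put $I_i=[t_{i-1}-\epsilon,t_i+\epsilon]$, and let $K_i\subset D_1$ be the projection of $K\cap(D_1\times I_i)$. We may assume that $K_i\times I_i\subset O$. A matching is locally constant in the vertical direction. So near $K_i\times I_i$ it is given by a single sequence of embeddings of a neighborhood of $K_i$. By Fact~\ref{EK}, and smooth approximation in the DIFF case, these agree near $K_i$ with CAT homeomorphisms $f_{i,n}$ of $\Int D_2$ that converge to the identity.

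For $0<i<m$, let $Z_i\subset K_i\cap K_{i+1}$ be the projection of $K\cap(D_1\times[t_i-\epsilon,t_i+\epsilon])$. The discrepancy $f_{i+1,n}f_{i,n}^{-1}$ is the identity near $Z_i$. Fact~\ref{EK} and its smooth version give CAT isotopies, supported in a fixed compact subset of $\Int D_1-Z_i$ and converging to the identity, whose final maps agree with the discrepancy near $D_0$. Insert these in the boxes $J_n(D_1\times[t_i-\epsilon,t_i+\epsilon])$.

The flow is unchanged near $K$. For $p$ near $D_0$, a single new orbit segment now passes through the positions $f_{1,n}(p),\dots,f_{m,n}(p)$ in turn. Match it with the segment of $\Phi_n'$ labeled $p$. This agrees with the old matching near $K\cap(D_0\times[0,1])$. So we have a matching near $K\cup(D_0\times[0,1])$, and the induction continues.

For large $n$, a matching on $M$ gives an equivariant local CAT homeomorphism from the flowspace of $\Phi_n'$ to that of the modified $\Phi_n$. Matched orbits stay close, and both are tracked by the comparison map of $\Psi$. So they have the same oriented endpoints. Apply Lemma~\ref{determines}.
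\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
(1) Work in TOP, and take a minimizing sequence $\Phi_n\sim\Phi$. By Lemma~\ref{tame}, after conjugation it converges tamely to $\Psi=\Psi(\Phi)$. The conjugations are deformations by Lemma~\ref{determines}. Proposition~\ref{join}, with $\Phi_n'=\Psi$, gives $\Phi\sim\Psi$.

(2) By (1), each component contains a pseudo-Anosov flow. It contains the whole isotopy class, by Lemma~\ref{determines}. Two pseudo-Anosov flows in one component have isomorphic data, by Proposition~\ref{stable}. Their straightenings are isotopic by Fact~\ref{facts}(4) and Lemma~\ref{determines}. So the flows themselves are isotopic by Corollary~\ref{fixed}.

(3) First let $\Phi$ and $\Phi'$ be smooth flows in the same component of $\QG(M)$. Mark them by the same data, and take a DIFF minimizing sequence for each. Lemma~\ref{tame} and Proposition~\ref{join} show that a smooth path of quasigeodesic vector fields joins $\Phi$ to $\Phi'$.

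By \cite{Shannon} and \cite[Theorem 5.11]{AT}, a transitive pseudo-Anosov flow is orbit equivalent to one that is smooth away from its singular orbits and has the standard prong model near them. In that model the generator is $\partial_t$ plus a transverse field that is homogeneous of degree one, so it is Lipschitz. The smooth structure on $M$ is unique up to isotopy. Hence some Lipschitz field $X_1$ generates a pseudo-Anosov flow isotopic to $\Psi(\Phi)$.

By (1), the flows of $X_0$ and $X_1$ lie in the same component. Mollification gives a short homotopy from each of these fields into the smooth fields. The flows vary continuously along these homotopies, and they remain quasigeodesic because $\QG(M)$ is open. Join the two smooth ends as above.
\end{proof}

\section{Homotopy classes of vector fields}\label{s:example}

\begin{proof}[Proof of Theorem~\ref{example}]
Let $M=\Gamma\backslash\bbH^3$ be obtained by $1/k$ surgery on each component of the Borromean rings, with $k$ large. It is a hyperbolic integer homology sphere. These manifolds have bounded volume, so by Borel's finiteness theorem \cite{Borel} we may assume that $M$ is not arithmetic.

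The link is fibered, with pseudo-Anosov monodromy, and the fiber has longitudinal boundary. So for large $k$ each filling slope meets the degeneracy curves at least three times. The suspension flow then extends to a pseudo-Anosov flow on $M$ without perfect fits, for which the cores $c_1,c_2,c_3$ are singular orbits; see \cite{Fried} and \cite[\S5]{AT}. Let $X$ be a Lipschitz generator, and use it to orient the $c_i$. Since there are no perfect fits, $X$ is quasigeodesic \cite{Fen12}. For the same reason, no positive multiple of a closed orbit is freely homotopic to a negative multiple of a closed orbit \cite{Fen99}.

A half-turn of the Borromean rings extends to an orientation-preserving diffeomorphism $f$ of $M$ that preserves the direction of $c_1$ and reverses that of $c_2$. On an integer homology sphere, homotopy classes of nonvanishing vector fields are classified by a numerical invariant that is preserved by orientation-preserving diffeomorphisms \cite[\S4]{Gompf}. So $X$ and $f_*X$ are homotopic. It remains to destroy the symmetry in a finite cover.

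By Margulis' theorem \cite{Margulis}, $\Gamma$ has finite index in its commensurator $\Lambda<\mathrm{Isom}(\bbH^3)$. Let $\Gamma_0<\Gamma$ be a normal subgroup of $\Lambda$ of finite index, with coset representatives $\lambda_1=1,\dots,\lambda_m$. Since $\Gamma_0$ normalizes no nontrivial finite subgroup, it contains a nontrivial element $\gamma$ whose axis has stabilizer $\langle\gamma\rangle$ in $\Lambda$ \cite[\S3]{Ols}. So no two of the elements $\lambda_i\gamma\lambda_i^{-1}$ have nontrivial powers that are conjugate in $\Gamma_0$.

The group $\Gamma_0$ is virtually special \cite{Agol}. By Wise's omnipotence theorem \cite{Wise}, the orders of such a family of elements in a finite quotient can be prescribed up to a common factor. Choose a finite quotient $\Gamma_0/\Gamma'$ in which these orders are pairwise distinct. An isometry that normalizes $\Gamma'$ lies in $\Lambda$ and preserves orders in $\Gamma_0/\Gamma'$. It therefore lies in $\Gamma_0$.

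The lifts of $X$ and $f_*X$ to $M'=\Gamma'\backslash\bbH^3$ are homotopic, quasigeodesic and pseudo-Anosov. Suppose that a homeomorphism takes the unoriented orbits of one to those of the other. By Mostow rigidity it is homotopic to an isometry, and hence to a deck transformation over $M$. These preserve both flows, so we may assume that the homeomorphism is homotopic to the identity.

If it preserves directions, then a negative multiple of $c_2$ is freely homotopic in $M$ to a positive multiple of a closed orbit of $X$. If it reverses them, the same is true of $c_1$. Neither is possible.
\end{proof}

\begin{thebibliography}{GMT03}

\bibitem[Ago13]{Agol} I.~Agol. The virtual Haken conjecture (with an appendix by I.~Agol, D.~Groves and J.~Manning). \emph{Doc. Math.} 18, 2013.

\bibitem[AT24]{AT} I.~Agol and C.~C.~Tsang. Dynamics of veering triangulations: infinitesimal components of their flow graphs and applications. \emph{Algebr. Geom. Topol.} 24, 2024.

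\bibitem[BBM24]{BBM} T.~Barthelm\'e, C.~Bonatti and K.~Mann. Non-transitive pseudo-Anosov flows. arXiv:2411.03586.

\bibitem[BM25]{BM} T.~Barthelm\'e and K.~Mann. Pseudo-Anosov flows: a plane approach. arXiv:2509.15375.

\bibitem[Bor81]{Borel} A.~Borel. Commensurability classes and volumes of hyperbolic 3-manifolds. \emph{Ann. Scuola Norm. Sup. Pisa} 8, 1981.

\bibitem[Cal06]{Cal} D.~Calegari. Universal circles for quasigeodesic flows. \emph{Geom. Topol.} 10, 2006.

\bibitem[Cal11]{CalBlog} D.~Calegari. Quasigeodesic flows on hyperbolic 3-manifolds. Blog post, lamington.wordpress.com, December 20, 2011.

\bibitem[CL26]{CL} D.~Calegari and I.~Loukidou. CaTherine wheels. arXiv:2604.24619.

\bibitem[dC99]{dC} A.~de Carvalho. Pruning fronts and the formation of horseshoes. \emph{Ergodic Theory Dynam. Systems} 19, 1999.

\bibitem[dCH01]{dCH} A.~de Carvalho and T.~Hall. Pruning theory and Thurston's classification of surface homeomorphisms. \emph{J. Eur. Math. Soc.} 3, 2001.

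\bibitem[EK71]{EK} R.~Edwards and R.~Kirby. Deformations of spaces of imbeddings. \emph{Ann. of Math.} 93, 1971.

\bibitem[Fat90]{Fathi} A.~Fathi. Homotopical stability of pseudo-Anosov diffeomorphisms. \emph{Ergodic Theory Dynam. Systems} 10, 1990.

\bibitem[Fen99]{Fen99} S.~Fenley. Foliations with good geometry. \emph{J. Amer. Math. Soc.} 12, 1999.

\bibitem[Fen12]{Fen12} S.~Fenley. Ideal boundaries of pseudo-Anosov flows and uniform convergence groups with connections and applications to large scale geometry. \emph{Geom. Topol.} 16, 2012.

\bibitem[FM01]{FM} S.~Fenley and L.~Mosher. Quasigeodesic flows in hyperbolic 3-manifolds. \emph{Topology} 40, 2001.

\bibitem[Fra13]{Fra13} S.~Frankel. Quasigeodesic flows and M\"obius-like groups. \emph{J. Differential Geom.} 93, 2013.

\bibitem[Fra15]{Fra15} S.~Frankel. Quasigeodesic flows and sphere-filling curves. \emph{Geom. Topol.} 19, 2015.

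\bibitem[Fra18]{Fra18} S.~Frankel. Coarse hyperbolicity and closed orbits for quasigeodesic flows. \emph{Ann. of Math.} 188, 2018.

\bibitem[FL25]{FL} S.~Frankel and M.~Landry. From quasigeodesic to pseudo-Anosov flows. arXiv:2510.02217.

\bibitem[Fri83]{Fried} D.~Fried. Transitive Anosov flows and pseudo-Anosov maps. \emph{Topology} 22, 1983.

\bibitem[Gab01]{Gabai} D.~Gabai. The Smale conjecture for hyperbolic 3-manifolds. \emph{J. Differential Geom.} 58, 2001.

\bibitem[GL26]{GL} D.~Gabai and L.~Q.~Li. Finiteness of Anosov and pseudo-Anosov flows on hyperbolic 3-manifolds. arXiv:2610.24190.

\bibitem[GMT03]{GMT} D.~Gabai, R.~Meyerhoff and N.~Thurston. Homotopy hyperbolic 3-manifolds are hyperbolic. \emph{Ann. of Math.} 157, 2003.

\bibitem[Gom98]{Gompf} R.~Gompf. Handlebody construction of Stein surfaces. \emph{Ann. of Math.} 148, 1998.

\bibitem[Han85]{Handel} M.~Handel. Global shadowing of pseudo-Anosov homeomorphisms. \emph{Ergodic Theory Dynam. Systems} 5, 1985.

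\bibitem[Mar91]{Margulis} G.~Margulis. \emph{Discrete subgroups of semisimple Lie groups}. Springer, 1991.

\bibitem[Mun60]{Munkres} J.~Munkres. Obstructions to the smoothing of piecewise-differentiable homeomorphisms. \emph{Ann. of Math.} 72, 1960.

\bibitem[Nad92]{Nadler} S.~Nadler. \emph{Continuum theory: an introduction}. Marcel Dekker, 1992.

\bibitem[Ols93]{Ols} A.~Olshanskii. On residualing homomorphisms and $G$-subgroups of hyperbolic groups. \emph{Internat. J. Algebra Comput.} 3, 1993.

\bibitem[Sch66]{Schmidt} W.~Schmidt. On badly approximable numbers and certain games. \emph{Trans. Amer. Math. Soc.} 123, 1966.

\bibitem[Sha21]{Shannon} M.~Shannon. Hyperbolic models for transitive topological Anosov flows in dimension three. arXiv:2108.12000.

\bibitem[Sma59]{Smale} S.~Smale. Diffeomorphisms of the 2-sphere. \emph{Proc. Amer. Math. Soc.} 10, 1959.

\bibitem[Wis21]{Wise} D.~Wise. \emph{The structure of groups with a quasiconvex hierarchy}. Ann. of Math. Studies 209, 2021.

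\end{thebibliography}

\end{document}
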